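\documentclass{amsart}
\usepackage{amssymb}
\usepackage{tikz-cd}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GC}{GC}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator*{\hocolim}{hocolim}
\newcommand{\BDiff}{B\!\Diff}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
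\newcommand{\C}{\mathbb C}
\newcommand{\hq}{/\!\!/}

\title{Graph homology and bundles of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the homology of Kontsevich's commutative graph complex embeds, in every degree, in the rational homology of the moduli space of the 3-manifold $\#^g(S^1\times S^2)$ with $n\geq 1$ balls removed.
The same holds for the odd graph complex after twisting by a sign.
Consequently, all of the top weight cohomology of $\cM_{g,n}$ is realized by characteristic classes of 3-manifold bundles.
The classes are detected by a Gysin map, which intersects a family of conformally flat 3-manifolds with the locus where the holonomy preserves a round 2-sphere.
\end{abstract}

\maketitle

A trivalent graph is a recipe for a family of surfaces: take a pair of pants for each vertex, and glue along each edge by an arbitrary rotation.
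The recipe works equally well one dimension higher, with three-holed 3-spheres in place of pairs of pants.
If the graph has first Betti number $g$ and $n \geq 1$ legs, the outcome is a bundle over a closed manifold of dimension $7g+5n-7$, with fibre
\[
	U_{g,n} = \#^g(S^1\times S^2) \setminus (\text{$n$ open balls})
\]
and with trivialized boundary.
These bundles satisfy the IHX relation in homology, and graphs with vertices of higher valence give chains of higher dimension.
We thus arrive at a map from the homology of Kontsevich's graph complex to that of the moduli space $\BDiff_\partial(U_{g,n})$, and at the question of whether this map loses any information.

For surfaces the corresponding question has been answered.
Chan, Galatius, and Payne \cite{cgp1,cgp2} identified graph homology with the top weight cohomology of the moduli space of curves $\cM_{g,n}$, and Hainaut and Petersen \cite{hp} showed that it already appears in the cohomology of the handlebody group.
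In dimensions four and above, graphs give characteristic classes of disc bundles by way of configuration space integrals \cite{kontsevich,watanabe}.
Discs have nothing to offer in dimension three, since $\Diff_\partial(D^3)$ is contractible \cite{hatcher}, and the manifolds $U_{g,n}$ are the natural place to look instead.

The study of their moduli spaces was opened up by Boyd, Bregman, and Steinebrunner.
In \cite{bbs1} they proved that $\BDiff_\partial(M)$ is homotopy finite for every compact connected orientable 3-manifold with nonempty boundary.
In \cite{bbs2} they described the moduli space of $\#^g(S^1\times S^2)$ as a homotopy colimit over a category of graphs, and used the associated spectral sequence to compute its rational cohomology ring for $g=2$.
As they point out, little is known for general $g$.
The difficulty lies in the higher differentials.
For handlebodies there is a similar spectral sequence, due to Giansiracusa \cite{giansiracusa}, and it degenerates because the framed little 2-discs form a formal cyclic operad \cite{gs}.
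That argument is unavailable here, as the framed little 3-discs operad is not formal \cite{kw}.

We show that, nevertheless, no graph homology is lost.
Write $\GC^{g,n}$ for the graph complex, graded so that trivalent graphs have degree zero (Definition~\ref{def graph complex}).
Our main result, Theorem~\ref{main theorem}, gives an injection
\[
	H_p\big(\GC^{g,n}(L)\big) \hookrightarrow H_{p+7g+5n-7}\big(\BDiff_\partial(U_{g,n}); L\big)
\]
for all $g, n \geq 1$ and all $p$, where $L$ is any coefficient system on graphs with finite monodromy.
Constant coefficients give the even graph complex, and the determinant of $H_1$ gives the odd one.
It follows that the whole top weight cohomology of $\cM_{g,n}$ occurs in the cohomology of $\BDiff_\partial(U_{g,n})$ (Corollary~\ref{cor top weight}).
It also follows that, for even $g$, the total Betti number of $\BDiff_\partial(U_{g,1})$ in degrees $7g-1$ through $8g-4$ is at least $g^{(1-o(1))g}$ (Corollary~\ref{cor growth}).
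These degrees are far above $2g-2$, where the rational cohomology pulled back from $\Aut(F_g)$ ends.
We do not determine the rest of the cohomology, and we do not treat the closed case $n=0$.

The proof transports the problem from dimension three to dimension two, where Hodge theory applies.
We model the moduli space by conformally flat structures, built from the conformal balls that Budney used to make the framed discs into a cyclic operad \cite{budney}.
Inside this model, the structures whose holonomy preserves a round 2-sphere form a co-oriented submanifold, and each of them determines a surface.
Intersecting with this submanifold turns the 3-dimensional recipe above into the 2-dimensional one.
For unframed operads, a wrong-way map of this kind is familiar as the Koszul dual of the inclusion of little 2-discs into little 3-discs \cite{fresse,cs}.

\subsection*{Overview}
Section~\ref{section graphs} introduces the category of graphs, and extracts a chain complex from the top degree homology of any diagram on it.
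The next two sections supply the diagrams to which this is applied: a 3-dimensional one in Section~\ref{section model}, and a 2-dimensional one in Section~\ref{section curves}.
Both adapt existing constructions.
The new material is in the last two sections.
In Section~\ref{section gysin} we construct the Gysin map between the two diagrams, and in Section~\ref{section main} we show that it is an isomorphism in top degree and deduce the main theorem.

\subsection*{Notational conventions}
Integers $g\geq 1$ and $n\geq 1$ are fixed throughout, and we set
\[
	q_3 = 7g+5n-7, \qquad q_2 = 3g+2n-3, \qquad c = q_3-q_2 = 4g+3n-4.
\]
Chains and homology are rational, $\det V$ is the top exterior power of $V$, and $X \hq G$ denotes homotopy orbits.
A \emph{frame} at a point of an oriented manifold is a positively oriented basis of the tangent space, taken up to a common positive scalar.

\section{The graph category \texorpdfstring{$\cG$}{G}}\label{section graphs}

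Both moduli spaces that we compare are assembled from pieces indexed by graphs, and in both cases the homology of the pieces ends in a degree that is independent of the graph.
In this section we define the indexing category and the graph complex.
We then show, in Lemma~\ref{lemma edge map}, how the top degree homology of the pieces maps to the homology of the whole.

\begin{definition}[Graphs]
The objects of $\cG$ are the finite connected graphs with first Betti number $g$ and with $n$ legs, labelled $1, \dots, n$, in which every vertex has valence $|v| \geq 3$.
Here $|v|$ counts the \emph{flags} at $v$, that is, the half-edges and the legs.
A morphism is a collapse of a forest followed by an isomorphism, and we call a morphism $\Gamma' \to \Gamma$ a \emph{refinement} of $\Gamma$.
We write $V(\Gamma)$ for the set of vertices and $E(\Gamma)$ for the set of edges, which does not include the legs.
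The \emph{excess} of $\Gamma$ is
\[
	\delta(\Gamma) = \sum_{v} (|v|-3) = 3g-3+n-|E(\Gamma)|.
\]
\end{definition}

A refinement amounts to inserting a tree at each vertex.
The refinements of $\Gamma$ therefore form a finite poset, up to equivalence, in which each strict step lowers the excess.

\begin{definition}[Graph complex]\label{def graph complex}
A \emph{coefficient system} is a functor $L$ from $\cG$ to finite-dimensional $\Q$-vector spaces which inverts all morphisms and whose monodromy group is finite.
Set
\[
	\GC^{g,n}_p(L) = \bigoplus_{\delta(\Gamma) = p} \big( \det \Q^{E(\Gamma)} \otimes L_\Gamma \big)_{\Aut(\Gamma)},
\]
with one summand for each isomorphism class.
The differential takes $\Gamma$ to the sum of its refinements with exactly one new edge, this edge being placed first in the ordering.
\end{definition}

\begin{example}\label{example coefficients}
For $L=\Q$ we obtain the even graph complex.
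It is isomorphic to the linear dual of the marked graph complex $G^{(g,n)}$ of \cite{cgp2}, in which a graph has degree $|E(\Gamma)|-2g$.
For $L_\Gamma = \det H_1(\Gamma)$ we obtain the odd graph complex (see \cite{cv}).
In this case $H_0$ is the space of connected $g$-loop Jacobi diagrams with $n$ labelled legs, modulo the AS and IHX relations.
\end{example}

\begin{definition}
A $\cG$-diagram $A$ of chain complexes has \emph{height $q$} if $H_i(A_\Gamma) = 0$ for all $\Gamma$ and all $i > q$.
Let $F_pA$ be the homotopy colimit of $A$ over the graphs of excess at most $p$, and put
\[
	T_p(A) = H_{p+q}(F_pA, F_{p-1}A).
\]
The connecting homomorphisms make $T(A)$ a chain complex.
\end{definition}

The layers of this filtration have the usual description.
If $\partial A_\Gamma$ denotes the homotopy colimit of $A$ over the non-invertible refinements of $\Gamma$, then
\begin{equation}\label{eq layers}
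	F_pA / F_{p-1}A \simeq \bigoplus_{\delta(\Gamma)=p} \operatorname{cone}(\partial A_\Gamma \to A_\Gamma)_{\Aut(\Gamma)}.
\end{equation}

\begin{lemma}\label{lemma edge map}
For diagrams of height $q$ there is a natural \emph{edge map}
\[
	H_p(T(A)) \to H_{p+q}(\hocolim A).
\]
If a map $A \to A'$ of such diagrams induces an isomorphism on $H_q$ at every graph, then $T(A) \to T(A')$ is an isomorphism.
\end{lemma}
\begin{proof}
Suppose $\delta(\Gamma) = p$.
The poset of non-invertible refinements of $\Gamma$ has dimension $p-1$.
Hence the cone in \eqref{eq layers} is the total complex of a double complex with columns $0, \dots, p$, each of which is a sum of values of $A$.
Its homology vanishes above degree $p+q$, and in degree $p+q$ it is the kernel of the map on $H_q$ from column $p$ to column $p-1$.
This proves the second claim.

By induction, $H_i(F_pA) = 0$ for $i > p+q$.
The long exact sequences now identify $H_{p+q}(F_pA)$ with the cycles in $T_p(A)$, and show that the boundaries die in $F_{p+1}A$.
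The edge map is induced by $F_pA \to \hocolim A$.
\end{proof}

If $X$ is a diagram of spaces, we abbreviate $T(C_*(X) \otimes L)$ to $T(X;L)$.

\section{A conformal model for the moduli space}\label{section model}

In this section we present $\BDiff_\partial(U_{g,n})$ as the homotopy colimit of a diagram $N$ of height $q_3$.
This is a version with boundary of the description in \cite{bbs2}.
For our purposes it is important that $N$ consists of finite-dimensional manifolds and that each point has a holonomy, so we give the construction in full and derive Proposition~\ref{prop model} from \cite{bbs1}.

Let $G = \SO^+(4,1)$ be the group of orientation-preserving M\"obius transformations of $S^3 = \R^3 \cup \{\infty\}$, and let $\Fr$ be the manifold of frames in $S^3$ which are orthonormal up to scale.
These have dimensions $10$ and $6$.
The horizontal planes
\[
	\Pi_t = (\R^2 \times \{t\}) \cup \{\infty\}
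\]
are all tangent at $\infty$.
Fix a frame $f_\infty \in \Fr$ at $\infty$ whose third vector is normal to them and points into the upper half-spaces.
Its stabilizer in $G$ is the contractible group of translations and dilations.

Given $\Gamma \in \cG$, we use the first leg as a base point.
Write $\pi$ for the fundamental group and $\widetilde\Gamma$ for the universal cover.
This is a tree with a distinguished leg, which we call the \emph{root}.

\begin{definition}[Round structures]
A \emph{round structure} on $\Gamma$ consists of a homomorphism $\rho : \pi \to G$ and two $\rho$-equivariant assignments: a frame $f(\ell) \in \Fr$ for each leg $\ell$ of $\widetilde\Gamma$, and a closed round ball $\beta(e) \subset S^3$ for each oriented edge $e$ of $\widetilde\Gamma$.
We require that
\begin{enumerate}
	\item the frame at the root is $f_\infty$,
	\item reversing $e$ replaces $\beta(e)$ by the closure of its complement, and
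	\item at each vertex, the balls of the outgoing edges and the base points of the frames of the legs are pairwise disjoint.
\end{enumerate}
The pair $(\rho,f)$ is the \emph{holonomy}.
We write $N_\Gamma$ for the space of round structures.
\end{definition}

Let $R_\Gamma$ be the space of all pairs $(\rho, f)$ satisfying (1).
A basis of $\pi$ and lifts of the other legs identify $R_\Gamma$ with $G^g \times \Fr^{n-1}$.
The space $N_\Gamma$ is an open subset of the product of $R_\Gamma$ with $|E(\Gamma)|$ copies of the manifold of round balls.
Thus $N_\Gamma$ is a manifold and $N_\Gamma \to R_\Gamma$ is a submersion.

If $e$ runs from $v$ to $w$, then by (2) and (3) the balls and points at the remaining flags of $w$ lie in the interior of $\beta(e)$.
Condition (3) therefore survives the collapse of $e$.
Forgetting the balls of the collapsed edges makes $N$ a functor on $\cG$, and the structure maps leave the holonomy unchanged.

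\begin{lemma}\label{lemma nesting}
In a round structure, distinct legs of $\widetilde\Gamma$ have distinct base points, and the interior of each ball $\beta(e)$ contains the base point of some leg.
\end{lemma}
\begin{proof}
By the preceding observation and induction, every leg beyond $e$ has its base point in the interior of $\beta(e)$.
Together with (3), this gives the first claim.
For the second we need a leg beyond $e$.
If the part of $\widetilde\Gamma$ beyond $e$ is finite, then an outermost vertex carries legs.
If it is infinite, then it has vertices arbitrarily far from $e$, and every vertex of $\widetilde\Gamma$ is within a bounded distance of a leg.
\end{proof}

For $x \in N_\Gamma$ and a vertex $v$ of $\widetilde\Gamma$, let $\Omega_v$ be the complement in $S^3$ of the interiors of the balls at $v$.
The group $\pi$ acts freely and properly on the open set $\Omega = \bigcup_v \Omega_v$.
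The quotient $U_x = \Omega / \pi$ is diffeomorphic to $U_g = \#^g(S^1 \times S^2)$.
It carries $n$ frames, as well as a system of spheres with dual graph $\Gamma$.
The manifolds $U_x$ form a smooth bundle over $N_\Gamma$, naturally in $\Gamma$.

Fix $n$ frames at distinct points of $U_g$, and let $\cD$ be the group of diffeomorphisms of $U_g$ fixing them.
This group is weakly equivalent to $\Diff_\partial(U_{g,n})$.

\begin{proposition}\label{prop model}
The bundles $U_x$ are classified by a weak equivalence
\[
	\hocolim_{\cG} N \to B\cD \simeq \BDiff_\partial(U_{g,n}).
\]
\end{proposition}

We first treat one graph at a time.
Let $S_\Gamma$ be the space of systems of disjoint spheres $\Sigma \subset U_g$ which avoid the marked points and cut $U_g$ into holed 3-spheres, each equipped with an isomorphism from its dual graph to $\Gamma$.
Deleting spheres makes $S$ a functor on $\cG$.
The group $\cD$ acts transitively on $S_\Gamma$, and the stabilizer $\cD_\Sigma$ consists of the diffeomorphisms which preserve each sphere and each of its sides.

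\begin{lemma}\label{lemma local model}
The classifying map $N_\Gamma \to B\cD_\Sigma$ is a weak equivalence, and
\[
	N_\Gamma \simeq \SO(3)^{g+n-1} \times \prod_v \Conf_{|v|-1}(\R^3).
\]
In particular, $C_*(N)$ has height $q_3$, and $H_{q_3}(N_\Gamma)$ has dimension $\prod_v (|v|-2)!$.
\end{lemma}
\begin{proof}
Orient the edges of $\Gamma$, and let $N'_\Gamma \to N_\Gamma$ be the principal $\PSL_2(\C)^{E(\Gamma)}$-bundle of conformal parametrizations of the spheres.
The inclusion $\PSL_2(\C) \to \Diff^+(S^2)$ is a weak equivalence \cite{smale}.
So, for the first claim, it suffices to compare $N'_\Gamma$ with the classifying space of the subgroup of $\cD_\Sigma$ fixing $\Sigma$ pointwise.
The latter is equivalent to $\prod_v B\cD_v$, where $\cD_v$ is the group of diffeomorphisms of the piece at $v$ fixing its boundary and its frames.

Let $X_v$ be the space of pairwise disjoint configurations in $S^3$ consisting of a conformally parametrized round ball for each half-edge at $v$ and an element of $\Fr$ for each leg at $v$.
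There is at least one half-edge, so $X_v \to X_v/G$ is a trivial principal bundle.
A conformal map between round 2-spheres extends to a unique element of $G$.
Hence the parametrizations (composed with a reflection at one end of each edge) determine the gluings, and $\prod_v X_v/G$ is the quotient of $N'_\Gamma$ by the contractible stabilizer of $f_\infty$.
On the other hand, $B\cD_v \simeq X^{\mathrm{sm}}_v \hq \Diff^+(S^3)$, where $X^{\mathrm{sm}}_v$ is defined using arbitrary smooth balls and frames.
Shrinking the balls shows that $X_v$ and $X^{\mathrm{sm}}_v$ are both equivalent to the framed configuration space of $S^3$, and $G \to \Diff^+(S^3)$ is a weak equivalence by \cite{hatcher}.
Thus $X_v/G \simeq B\cD_v$, which proves the first claim.

For the second, choose a spanning tree of $\Gamma$, rooted at the first leg.
Each vertex has one flag pointing towards the root.
Moving that flag to $\infty$ gives
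\[
	X_v/G \simeq \Conf_{|v|-1}(\R^3) \times \SO(3)^{|v|-1},
\]
and $N_\Gamma$ is equivalent to the homotopy orbits of $\SO(3)^{E(\Gamma)}$ acting on the product of these spaces.
For each edge, select one of its flags which does not point towards the root.
Every orbit contains exactly one point at which all the selected frames are standard: normalize along the spanning tree, working outward from the root, and then along the remaining edges.
This leaves $\sum_v (|v|-1) - |E(\Gamma)| = g+n-1$ factors of $\SO(3)$.

Finally, the homology of $\Conf_k(\R^3)$ ends in degree $2(k-1)$, where it has dimension $(k-1)!$.
Since $\sum_v (|v|-2) = 2g-2+n$, the homology of $N_\Gamma$ ends in degree $3(g+n-1) + 2(2g-2+n) = q_3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop model}]
We use the following theorem from \cite[\S 3]{bbs1}: if $M \not\cong S^1 \times S^2$ is a compact connected orientable 3-manifold, then the topological poset of systems of disjoint, pairwise non-isotopic spheres which cut $M$ into holed irreducible manifolds has contractible realization.
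Apply this to $U_{g,n}$, whose interior we identify with the complement of the marked points in $U_g$.
The pieces are then holed 3-spheres.
We may exclude spheres which bound a ball or are parallel to the boundary, since discarding them is a deformation retraction of posets.
As disjoint isotopic essential spheres are parallel \cite{laudenbach}, the remaining systems are those whose dual graph lies in $\cG$.
The poset they form is equivalent to the topological category of elements of $S$.
Hence $\hocolim S$ is weakly contractible.

Let $\widetilde N_\Gamma \to N_\Gamma$ be the principal $\cD$-bundle of frame-preserving diffeomorphisms $U_x \to U_g$.
Recording the image of the spheres gives a natural $\cD$-equivariant map $\widetilde N_\Gamma \to S_\Gamma$.
It is a weak equivalence, since on homotopy orbits it is the map of Lemma~\ref{lemma local model}.
So $\hocolim \widetilde N$ is weakly contractible, and the result follows on passing to homotopy orbits.
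\end{proof}

Through Proposition~\ref{prop model}, every coefficient system on $\cG$ determines a local system on $\BDiff_\partial(U_{g,n})$, for which we use the same letter.
Since $H_1(U_x) \cong H_1(\Gamma)$, the system $\det H_1(\Gamma)$ corresponds to the action of diffeomorphisms on $\det H_1(U_{g,n})$.

\section{Totally degenerate curves}\label{section curves}

We turn to the 2-dimensional counterpart $M$ of the diagram $N$.
It is made of corners of a compactified moduli space of curves, so that $T(M;L)$ is visibly the graph complex.
We show in Proposition~\ref{prop curves injective} that its edge map is injective, for reasons of weight.
With constant coefficients, this is the known statement about handlebody groups mentioned in the introduction \cite{giansiracusa,gs,hp}.

Let $\widehat\cM$ be the moduli space of stable curves of genus $g$ with $n$ marked points, decorated with a tangent ray at each marked point and with a ray in the tensor product of the two tangent lines at each node \cite{ksv}.
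This is a torus bundle over the real oriented blow-up of $\overline\cM_{g,n}$ along its boundary divisor.
It is a compact oriented manifold with corners, of dimension $6g-6+3n$.
It is also a classifying space for the mapping class group $\Mod$ of a genus $g$ surface with $n$ framed points, or equivalently with $n$ boundary components.

\begin{definition}
For $\Gamma \in \cG$, let $M_\Gamma$ be the space of decorated curves all of whose components have geometric genus zero, together with a morphism from the dual graph to $\Gamma$.
\end{definition}

Thus $M_\Gamma$ is a principal torus bundle of rank $|E(\Gamma)|+n$ over the real oriented blow-up of $\prod_v \overline\cM_{0,|v|}$.
It is a compact connected manifold with corners, of dimension $q_2 + \delta(\Gamma)$, whose closed faces are the $M_{\Gamma'}$ for the refinements $\Gamma' \to \Gamma$.

We also need a purely topological description.
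Let $\mathcal C_\Gamma$ be the $\Mod$-set of isotopy classes of multicurves which cut the surface into pieces of genus zero, each equipped with an isomorphism from its dual graph to $\Gamma$.
The closed faces of the universal cover of $\widehat\cM$ are contractible and are indexed by multicurves \cite{harvey,looijenga}.
Consequently there is a natural weak equivalence
\begin{equation}\label{eq multicurves}
	M_\Gamma \simeq \mathcal C_\Gamma \hq \Mod.
\end{equation}
When $\Gamma$ is trivalent, $M_\Gamma$ is a torus of dimension $q_2$.
Its fundamental group has as a basis the Dehn twists about the curves of a pants decomposition and about the framed points.

Recall that $\cM_{0,m}$ is the complement of a hyperplane arrangement in $\C^{m-3}$.
Its cohomology in degree $i$ is pure of weight $2i$, and ends in degree $m-3$, where it has dimension $(m-2)!$ (see \cite{getzler}).

\begin{lemma}\label{lemma curves top}
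The diagram $C_*(M)$ has height $q_2$.
The space $H_{q_2}(M_\Gamma)$ has dimension $\prod_v (|v|-2)!$, and it is spanned by the classes of the tori $M_{\Gamma'}$ for the trivalent refinements $\Gamma' \to \Gamma$.
\end{lemma}
\begin{proof}
A class in $H^{m-3}(\cM_{0,m})$ whose iterated residues at all the zero-dimensional strata vanish has weight less than $2(m-3)$, and so is zero.
Hence $H_{m-3}(\cM_{0,m})$ is spanned by the tori lying over these strata in the blow-up.
The Serre spectral sequence of the torus bundle shows that the homology of $M_\Gamma$ ends in degree $\delta(\Gamma) + |E(\Gamma)| + n = q_2$.
It also shows that taking preimages identifies $\bigotimes_v H_{|v|-3}(\cM_{0,|v|})$ with $H_{q_2}(M_\Gamma)$.
The preimages of the products of the tori above are the $M_{\Gamma'}$.
\end{proof}

\begin{proposition}\label{prop curves injective}
For every coefficient system $L$ we have $T(M;L) \cong \GC^{g,n}(L)$, and the edge map
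\[
	H_p(T(M;L)) \to H_{p+q_2}(\hocolim M; L)
\]
is injective.
\end{proposition}
\begin{proof}
By \eqref{eq layers}, a graph $\Gamma$ contributes to $T(M;L)$ the coinvariants of the tensor product of $L_\Gamma$ with the top homology of $(M_\Gamma, \partial M_\Gamma)$.
The manifold $M_\Gamma$ is immersed in the oriented manifold $\widehat\cM$, with one normal direction for each edge, so this top homology is $\det \Q^{E(\Gamma)}$.
The boundary of a fundamental chain is the sum of the fundamental chains of the faces of codimension one.
This gives the first claim.

Let $Z \subset \overline\cM_{g,n}$ be the closed substack of curves whose components all have geometric genus zero, and let $Z_p \subset Z$ be the union of the strata of excess at most $p$.
Taking dual graphs, $L$ defines a local system on $Z$ with finite monodromy.
Write $b : \widehat\cM \to \overline\cM_{g,n}$ for the projection.
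The map $\hocolim M \to b^{-1}(Z)$ carries the filtration by excess to the filtration by the $b^{-1}(Z_p)$, and by \eqref{eq layers} it is a homology isomorphism on each layer.
So it is enough to show that the spectral sequence of the latter filtration degenerates at the second page.

We work with the dual spectral sequence.
As $b$ is proper, this is
\[
	E_1^{p,q} = H_c^{p+q}(Z_p \setminus Z_{p-1};\, Rb_*\Q \otimes L^\vee) \Longrightarrow H^{p+q}(Z;\, Rb_*\Q \otimes L^\vee).
\]
Let $j$ be the algebraic map to $\overline\cM_{g,n}$ from the moduli space of smooth curves with nonzero tangent vectors at the marked points.
Its domain is an $\R^n$-bundle over the interior of $\widehat\cM$, whence $Rb_*\Q \simeq Rj_*\Q$.
The local system $L^\vee$ is a summand of the pushforward of $\Q$ from a finite \'etale cover, so it is pure of weight zero.
By \cite{saito}, we thus have a spectral sequence of mixed Hodge structures.\footnote{To stay among varieties, one can pull back to a smooth projective Galois cover of $\overline\cM_{g,n}$ \cite{bp} and take invariants at the end.}

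A stratum of $Z_p \setminus Z_{p-1}$ is a finite quotient of the $p$-dimensional variety $\prod_v \cM_{0,|v|}$.
On this variety $L$ is constant, and $R^k j_* \Q$ is a constant sum of copies of $\Q(-k)$.
By Poincar\'e duality, its compactly supported cohomology in degree $a$ is pure of weight $2(a-p)$.
The contributions to $E_1^{p,q}$ have $a+k = p+q$, so $E_1^{p,q}$ is pure of weight $2(a-p)+2k = 2q$.
For $r \geq 2$ the differential $d_r$ changes $q$, and therefore vanishes.
\end{proof}

\section{Using planar structures to lower the dimension}\label{section gysin}

In this section we construct a map $\theta : C_*(N) \to C_*(M)[c]$ in the derived category of $\cG$-diagrams.
It is defined by intersecting with a submanifold $P_\Gamma \subset N_\Gamma$.
For this to be natural, the codimension must not depend on $\Gamma$.
We achieve this by imposing a condition on the holonomy alone, and none on the balls.

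\begin{definition}[Planar structures]
A pair $(\rho,f) \in R_\Gamma$ is \emph{planar} if there is a $t \in \R$ such that
\begin{enumerate}
	\item $\rho(\pi)$ preserves the half-space above $\Pi_t$, and
	\item each frame $f(\ell)$ is based on $\Pi_t$, and its third vector is the normal pointing into this half-space.
\end{enumerate}
We write $P_\Gamma \subset N_\Gamma$ for the set of round structures with planar holonomy.
\end{definition}

\begin{lemma}\label{lemma submanifold}
The set $P_\Gamma$ is a closed submanifold of $N_\Gamma$ of codimension $c$, on which $t$ is a smooth function.
Each map $N_{\Gamma'} \to N_\Gamma$ is transverse to $P_\Gamma$, with preimage $P_{\Gamma'}$, and there are co-orientations preserved by all of these maps.
\end{lemma}
\begin{proof}
Let $H \cong \PSL_2(\C)$ be the stabilizer in $G$ of the half-space above $\Pi_0$, and let $\Fr_0 \cong \SO(3)$ be the set of frames satisfying (2) for $t=0$.
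Choose coordinates $R_\Gamma \cong G^g \times \Fr^{n-1}$, and let $\gamma$ be the first generator of $\pi$.
By Lemma~\ref{lemma nesting}, the holonomy of a round structure lies in the open set $R^\circ$ where $\rho(\gamma)\infty \neq \infty$.

Let $z : R^\circ \to \R$ be the last coordinate of the point $\rho(\gamma)\infty$.
For a planar pair we must have $t = z$.
Vertical translations act on $R^\circ$ and identify it with $\R \times z^{-1}(0)$.
Under this identification, the planar pairs are
\[
	\R \times \big( R^\circ \cap (H^g \times \Fr_0^{n-1}) \big).
\]
This is a closed submanifold of codimension $4g + 3(n-1) - 1 = c$.
The holonomy maps are submersions and are unchanged by collapses, so everything except the last claim follows.

Any two choices of coordinates differ by a sequence of moves of four kinds: permuting the generators, inverting one, multiplying one by another, and replacing the lift of a leg by a translate.
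Each of these preserves the orientation of $G^g \times \Fr^{n-1}$, because $G$ is connected and has even dimension $10$.
Each also preserves the orientation of $\R \times H^g \times \Fr_0^{n-1}$, because $H$ is connected and has even dimension $6$.
The resulting co-orientation is thus independent of the coordinates.
\end{proof}

Let $\nu_\Gamma$ be the normal bundle of $P_\Gamma$.
By Lemma~\ref{lemma submanifold}, the deformation to the normal bundle $(\nu_\Gamma \times \{0\}) \cup (N_\Gamma \times (0,1])$ is functorial in $\Gamma$.
It provides a natural zigzag of homology isomorphisms between the pairs $(N_\Gamma, N_\Gamma \setminus P_\Gamma)$ and $(\nu_\Gamma, \nu_\Gamma \setminus P_\Gamma)$.
The $\nu_\Gamma$ assemble into an oriented vector bundle over $\hocolim P$.
After replacing each $P_\Gamma$ by the homotopy colimit over all refinements of $\Gamma$, we may therefore cap with a single Thom cocycle.
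The outcome is a map
\begin{equation}\label{eq gysin}
	C_*(N) \to C_*(P)[c]
\end{equation}
in the derived category of diagrams.
At each graph it is the usual Gysin map: if a closed oriented manifold maps to $N_\Gamma$ transversely to $P_\Gamma$, then its class goes to the class of the preimage of $P_\Gamma$.

Now let $x \in P_\Gamma$, with plane $\Pi$.
By Lemma~\ref{lemma nesting}, there are points of $\Pi$ on both sides of each sphere $\partial\beta(e)$, so this sphere meets $\Pi$ transversely in a circle.
Each $\Omega_v \cap \Pi$ is then a 2-sphere with disjoint round discs removed.
It follows that $(\Omega \cap \Pi)/\pi$ is a closed oriented surface of genus $g$ with $n$ frames.
It carries a multicurve with pieces of genus zero and with dual graph $\Gamma$.

These surfaces form a bundle over $P_\Gamma$, naturally in $\Gamma$.
The associated $\Mod$-cover of $P_\Gamma$ maps equivariantly to $\mathcal C_\Gamma$, by recording the isotopy class of the multicurve.
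Passing to homotopy orbits and using \eqref{eq multicurves}, we obtain a map $C_*(P) \to C_*(M)$.

\begin{definition}
The map $\theta : C_*(N) \to C_*(M)[c]$ is the composite of \eqref{eq gysin} with the map just constructed.
\end{definition}

\section{The embedding theorem}\label{section main}

By Lemmas~\ref{lemma local model} and~\ref{lemma curves top}, the source and target of $\theta$ both have height $q_3$, and their top homology groups have the same dimension.
Here we evaluate $\theta$ on the families described at the start of the paper, and find that it identifies these groups.
The main theorem and its consequences follow.

\begin{theorem}\label{main theorem}
Let $g, n \geq 1$ and let $L$ be a coefficient system.
Then $T(N;L) \cong \GC^{g,n}(L)$, and for every $p$ the edge map
\[
	H_p\big(\GC^{g,n}(L)\big) \to H_{p+7g+5n-7}\big(\BDiff_\partial(U_{g,n}); L\big)
\]
is injective.
\end{theorem}

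\subsection{Plumbing along a trivalent graph}

Regard $S^3$ as the unit sphere of $\R^4 \subset \R^{4,1}$, and write $\hat y = (y,1)$ for the null vector of a point $y \in S^3$.
A unit spacelike vector $u$ corresponds to the round ball $\{ y \mid \langle u, \hat y \rangle \geq 0 \}$.
Let $y_1, y_2, y_3$ be three equally spaced points on the unit circle in $\R^2 \times 0$.
Since their sum is zero,
\begin{equation}\label{eq antipode}
	\widehat{-y_1} = \tfrac13 ( -\hat y_1 + 2 \hat y_2 + 2 \hat y_3 ),
\end{equation}
and similarly for $y_2$ and $y_3$.

For $\lambda > 1$, let $D_y \in G$ be the transformation which multiplies $\hat y$ by $\lambda$, multiplies $\widehat{-y}$ by $\lambda^{-1}$, and fixes $y^\perp \subset \R^4$.
Let $\beta_y$ be the image under $D_y^{1/2}$ of the hemisphere centred at $y$.
We fix $\lambda > 5/3$ so large that the three balls $\beta_{y_i}$ are disjoint.

\begin{definition}[Plumbing data]
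Let $\Gamma$ be trivalent, and at each vertex choose a bijection $h \mapsto y(h)$ from the flags to $\{y_1,y_2,y_3\}$.
A \emph{plumbing datum} consists of
\begin{itemize}
	\item for each edge $\{h,h'\}$, a rotation $A_h = A_{h'}^{-1} \in \SO(4)$ with $A_h\, y(h') = -y(h)$, and
	\item for each leg $h$, an orthonormal frame at $y(h)$.
\end{itemize}
The group $\SO(2)^{V(\Gamma)}$ acts on plumbing data by rotating the last two coordinates of $\R^4$ at each vertex.
We write $K$ for the quotient.
\end{definition}

The action is free because $\Gamma$ is connected and has a leg.
Thus $K$ is a closed orientable manifold of dimension
\[
	3(|E(\Gamma)|+n) - |V(\Gamma)| = 3(3g-3+2n) - (2g-2+n) = q_3.
\]

Put $\gamma_h = D_{y(h)} A_h$.
Then $\gamma_{h'} = \gamma_h^{-1}$, and $\gamma_h$ carries the closure of the complement of $\beta_{y(h')}$ onto $\beta_{y(h)}$.
We attach an element $\Phi_v \in G$ to each vertex $v$ of $\widetilde\Gamma$ as follows.
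At the vertex of the root, $\Phi_v$ is the rotation taking the frame of the first leg to $f_\infty$.
If an edge has flags $h$ at $v$ and $h'$ at $w$, then $\Phi_w = \Phi_v \gamma_h$.
The images under the $\Phi_v$ of the balls $\beta_{y(h)}$ and of the given frames form a round structure, with $\rho(\gamma) = \Phi_{\gamma v}\Phi_v^{-1}$.
This defines a smooth map $K \to N_\Gamma$.

\begin{lemma}\label{lemma plumbing}
The map $K \to N_\Gamma$ is transverse to $P_\Gamma$.
The preimage of $P_\Gamma$ is a torus $K'$, and the induced map $K' \to M_\Gamma$ is a homotopy equivalence.
In particular, $\theta[K] = \pm [M_\Gamma]$.
\end{lemma}
\begin{proof}
Suppose that a plumbing datum has planar holonomy, and let $u$ be the unit spacelike vector of its half-space.
Since $\rho$ fixes $u$, the vector $u_v = \Phi_v^{-1}u$ depends only on the image of $v$ in $\Gamma$.
For an edge with flags $h$ at $v$ and $h'$ at $w$ we have $u_v = \gamma_h u_w$.

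Set $a_h = \langle u_v, \widehat{y(h)} \rangle$ for each flag $h$ at $v$.
If $h$ is a leg, then $a_h = 0$.
For an edge $\{h,h'\}$, let $h_1$ and $h_2$ be the other two flags at $v$.
By \eqref{eq antipode},
\begin{equation}\label{eq contraction}
	a_{h'} = \big\langle u_v, \gamma_h \widehat{y(h')} \big\rangle
	= \lambda^{-1} \big\langle u_v, \widehat{-y(h)} \big\rangle
	= \frac{-a_h + 2a_{h_1} + 2a_{h_2}}{3\lambda}.
\end{equation}
Hence $\max_h |a_h| \leq \frac{5}{3\lambda} \max_h |a_h|$, and all the $a_h$ vanish.

Each $u_v$ is thus a unit vector in $0 \times \R^2 \subset \R^4$.
There is a unique element of $\SO(2)^{V(\Gamma)}$ which makes every $u_v$ equal to the fourth basis vector $e_4$.
In this gauge every $A_h$ fixes $e_4$, and every frame has $e_4$ as its third vector.
Conversely, any such datum is planar.
These conditions leave a circle of choices for each edge and for each leg, so $K'$ is a torus of dimension $|E(\Gamma)|+n = q_2$.

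For transversality, let $\xi$ be a tangent vector to $K$ at a point of $K'$ whose image is tangent to $P_\Gamma$.
Choose a curve of plumbing data with parameter $s$ and velocity $\xi$, and a curve in $P_\Gamma$ which agrees with its image to first order.
The half-spaces along the second curve give vectors $u(s)$.
We define $u_v(s)$ and $a_h(s)$ from these, using the first curve and a fixed lift of each vertex.
The equations above now hold up to $O(s^2)$.
The coefficients in \eqref{eq contraction} are constant, so the same estimate gives $a_h(s) = O(s^2)$.
After a smooth change of gauge, the vectors $u_v$, the vectors $A_h e_4$, and the third vectors of the frames are therefore all $e_4 + O(s^2)$.
Thus $\xi$ is tangent to $K'$.
It follows that the normal space of $K'$ injects into that of $P_\Gamma$, and both have dimension $q_3 - q_2 = c$.

Over $K'$, the surface is obtained by gluing fixed pairs of pants in the 2-sphere $e_4^\perp \cap S^3$ along rotations.
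The monodromy around the circle of an edge is the Dehn twist about the corresponding curve, up to inversion, and the monodromy around the circle of a leg is likewise the twist about the framed point.
These form a basis of $\pi_1(M_\Gamma)$, so the map of tori $K' \to M_\Gamma$ is a homotopy equivalence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main theorem}]
Let $\Gamma$ be any graph.
By Lemma~\ref{lemma plumbing} and naturality, the image of
\[
	\theta : H_{q_3}(N_\Gamma) \to H_{q_2}(M_\Gamma)
\]
contains $[M_{\Gamma'}]$ for every trivalent refinement $\Gamma' \to \Gamma$.
This map is therefore surjective by Lemma~\ref{lemma curves top}.
By Lemma~\ref{lemma local model} its source and target have the same dimension, so it is an isomorphism.

Tensor $\theta$ with $L$.
Lemma~\ref{lemma edge map} and Proposition~\ref{prop model} give an isomorphism $T(N;L) \cong T(M;L)$ and a commutative square
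\[ \begin{tikzcd}
H_p(T(N;L)) \rar \dar{\cong} & H_{p+q_3}(\BDiff_\partial(U_{g,n}); L) \dar{\theta} \\
H_p(T(M;L)) \rar[hook] & H_{p+q_2}(\hocolim M; L).
\end{tikzcd} \]
By Proposition~\ref{prop curves injective}, $T(M;L)$ is the graph complex and the bottom map is injective.
Hence so is the top map.
\end{proof}

\subsection{Consequences}

We record what Theorem~\ref{main theorem} says for the two coefficient systems of Example~\ref{example coefficients}.

\begin{corollary}\label{cor top weight}
If $2g-2+n \geq 2$, then for every $i$ there is a surjection
\[
	H^{i+4g+4n-4}\big(\BDiff_\partial(U_{g,n}); \Q\big) \twoheadrightarrow \Gr^W_{6g-6+2n} H^i(\cM_{g,n}; \Q).
\]
\end{corollary}
\begin{proof}
By \cite[Theorem 1.4 and Corollary 1.5]{cgp2}, the right-hand side is the homology of $G^{(g,n)}$ at graphs with $6g-6+2n-i$ edges.
Such graphs have excess $p = i - (3g-3+n)$, and $p + q_3 = i+4g+4n-4$.
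Now dualize Theorem~\ref{main theorem} with $L = \Q$.
\end{proof}

\begin{corollary}\label{cor growth}
As $g$ tends to infinity through even integers,
\[
	\sum_{i=7g-1}^{8g-4} \dim H^i\big(\BDiff_\partial(U_{g,1}); \Q\big) \geq g^{(1-o(1))g}.
\]
\end{corollary}
\begin{proof}
Let $G^{(g)}$ be the even graph complex without legs.
Its homology lies in degrees $0 \leq k \leq g-3$ \cite[Theorem 1.1]{willwacher}, and $H_k(G^{(g)})$ injects into $H_k(G^{(g,1)})$ \cite[Theorem 1.7]{cgp2}.
A graph of degree $k$ in $G^{(g,1)}$ has excess $g-2-k$, so Theorem~\ref{main theorem} gives
\[
	\dim H^{8g-4-k}\big(\BDiff_\partial(U_{g,1}); \Q\big) \geq \dim H_k(G^{(g)}).
\]
For even $g$, Borinsky \cite{borinsky} has shown that the Euler characteristic of $G^{(g)}$ has absolute value $(g/2\pi e)^g$, up to a factor which is polynomially bounded above and below.
\end{proof}

\begin{corollary}
The space of connected $g$-loop Jacobi diagrams with $n$ labelled legs, modulo AS and IHX, embeds in
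\[
	H_{7g+5n-7}\big(\BDiff_\partial(U_{g,n}); \det H_1(U_{g,n})\big).
\]
Under this embedding, a diagram goes to the class of its plumbing family $K$, up to sign.
\end{corollary}
\begin{proof}
This is the case $p=0$ and $L = \det H_1(\Gamma)$ of Theorem~\ref{main theorem}.
The second statement follows from Lemma~\ref{lemma plumbing}.
\end{proof}

\begin{remark}
The argument uses only the top homology of the spaces $N_\Gamma$, and says nothing about the differentials between the lower rows of the spectral sequence of $\hocolim N$.
It also depends on the presence of a leg.
When $n=0$, the group $\SO(2)^{V(\Gamma)}$ no longer acts freely on plumbing data, so a trivalent graph does not determine a closed manifold $K$ in the same way.
\end{remark}

\end{document}
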